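\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\del}{\partial}
\newcommand{\dba}{\overline{\partial}}
\newcommand{\dbinv}{\dba^{-1}}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\Rc}{\mathcal{R}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title{On a Continuation Method for the $\dba$-equation and
Reconstruction of Integrable Convection Coefficients from Local Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\parbox{12cm}{\small {\bf Abstract:}
Real convection coefficients in a planar Lipschitz domain are
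reconstructed from measurements on an arbitrary boundary arc. The method
covers $L^2$ coefficients and, for data defined through smooth
approximation, the whole supercritical range down to $L^1$. For measures
uniqueness fails.}
\end{center}

\section{Introduction}

Following the work of Nachman \cite{nachman} and of Brown and Uhlmann
\cite{BU} on the conductivity equation, Cheng and Yamamoto \cite{CY}
applied inverse scattering to the planar convection equation
\begin{equation}\label{conveq}
L_bu:=\Delta u+b\cdot\nabla u=0 .
\end{equation}
They showed that a real field $b\in L^p$, $p>2$, is determined by its
Dirichlet-to-Neumann map. Tamasan \cite{tamasan} gave a reconstruction
for compactly supported $b\in W^{\varepsilon,p}$, $p>2$, in a simply
connected domain, from data on the whole boundary. He also reports an
independent reconstruction by Tong, Cheng and Yamamoto. Nachman, Regev and
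Tataru \cite{NRT} extended the scattering transform to the scale invariant
space $L^2$, and reconstructed conductivities $\sigma$ with
$b=\nabla\log\sigma\in L^2$. For data on an arbitrary part of the boundary,
Imanuvilov, Uhlmann and Yamamoto \cite{IUY} proved uniqueness for
$b\in C^{5+\alpha}$. Harrach \cite{harrach} has recently proved uniqueness
from such data for bounded conductivities, with a constructive reduction
to full data in simply connected domains.

Here we reconstruct $b$ from data on any arc, in a domain of any
connectivity, and we lower the integrability to $L^1$. Below $L^2$ the
convection term is no longer a perturbation of the Laplacian, and unique
continuation for the $\dba$-equation can fail, see Mandache
\cite{mandache}. In place of the scattering transform we use a formula
which continues a solution of \eqref{conveq} along a segment, without
knowledge of the coefficient on that segment.

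We state the formula in the unit disc $\D$. Let $D_r=\{|z|<r\}$, fix
$0<\rho<1/2$ and let $T=\del D_\rho$. All vector fields are real, and
$L_b^*v=\nabla\cdot(\nabla v-bv)$. We assume the following.
\begin{itemize}
\item[(H1)] The fields $b^n$ are smooth on $\ol\D$, vanish on $D_{2\rho}$
and converge a.e.\ to $b$, and $B=\sup_n|b^n|\in L^1(\D)$. We write
$L_n=L_{b^n}$.
\item[(H2)] The kernels $G_n>0$ are smooth off the diagonal of
$\D\times\D$, with $L_nG_n(\cdot,\zeta)=-\delta_\zeta$ and
$L_n^*G_n(z,\cdot)=-\delta_z$. Their regular parts
$Q_n=G_n+\frac1{2\pi}\log|z-\zeta|$ converge locally uniformly on
$D_{2\rho}\times D_{2\rho}$ to a function $Q$.
\end{itemize}
The function $Q$ plays the role of the data. For $f\in L^2(T)$ let
$\Rc f$ be the holomorphic function in $D_{2\rho}$ with
\begin{equation}\label{defR}
\im\Rc f(\zeta)=-2\re\int_Tf(z)\,\del_zQ(z,\zeta)\,dz,\qquad
\re\Rc f(0)=0 .
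\end{equation}
Let $P_+$ and $P_-$ be the projections of $L^2(T)$ onto the nonnegative
and the negative powers of $z$, and let $\Pi f=P_+f-\re (P_+f)(0)$. For
$a\in\D$ and $s,\eta>0$ we use the phase
\begin{equation}\label{phase}
\Phi(z)=-is\sum_{j=1}^\infty j^{-1-\eta j}\Big(\frac az\Big)^j,
\qquad z\ne0 .
\end{equation}

\begin{theorem}[Continuation]\label{continuation}
Assume (H1) and (H2). Let $u_n>0$ solve $L_nu_n=0$ in $\D$ and converge
locally uniformly on $D_{2\rho}$ to a function $u$. Then, for almost every
$a\in\D$, the limit $u(a)=\lim u_n(a)$ exists, and there are $s_0>0$ and
$\eta_0(s)>0$ such that the Fredholm equation
\begin{equation}\label{bie}
m=1+\Pi\big(e^{-\Phi}\Rc(e^{\Phi}m)\big)
\end{equation}
has a unique solution $m\in L^2(T)$ for $0<s<s_0$, $0<\eta<\eta_0(s)$.
Moreover,
\begin{equation}\label{formula}
u(a)=u(0)+\lim_{s\to0}\,\limsup_{\eta\to0}\,
\frac1{\pi s}\re\int_Te^{\Phi}m\,\del u\,dz .
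\end{equation}
\end{theorem}

In the next theorem a partial derivative means the limit of the difference
quotients, locally in measure. On $W^{1,1}_{loc}$ this is the weak
derivative.

\begin{theorem}[Inversion]\label{inversion}
Let $u^1,u^2$ be two limits as in Theorem \ref{continuation}, with
$1,u^1,u^2$ linearly independent on $D_{2\rho}$. Then $u^1,u^2$ have first
and second derivatives in measure. Almost everywhere in $\D$, the vectors
$\nabla u^1,\nabla u^2$ are linearly independent and $b$ is the solution of
\begin{equation}\label{algebraic}
b\cdot\nabla u^1=-\Delta u^1,\qquad b\cdot\nabla u^2=-\Delta u^2 .
\end{equation}
\end{theorem}

Now let $\Om\subset\R^2$ be a bounded Lipschitz domain, and let
$\Gamma\subset\del\Om$ be relatively open and nonempty. Suppose first that
$b\in L^2(\Om)$. For $g\in W^{2/3,3}(\del\Om)$, equation \eqref{conveq}
has a unique solution $u\in W^{1,3}(\Om)$ with trace $g$, see Section 3.
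The local Dirichlet-to-Neumann map is
\begin{equation}\label{dn}
\langle\Lambda_bg,\phi\rangle=\int_\Om(\nabla u\cdot\nabla\phi
-\phi\,b\cdot\nabla u)\,dx,
\end{equation}
where $\phi\in C_c^\infty(\R^2)$, and both $g$ and $\phi|_{\del\Om}$ have
compact support in $\Gamma$.

Below $L^2$ one has to say which solutions are measured. We use limits of
solutions with smooth coefficients, the approximation solutions of Zhikov
\cite{zhikov}. Let $b\in L^1(\Om)$. We call $\Lambda$ \emph{a
Dirichlet-to-Neumann map of $b$} if there are an open set
$O\supset\Gamma$ and fields $b^n\in C_c^\infty(\Om)$ such that
\begin{equation}\label{approx}
b^n\to b\quad\text{in }L^1(\Om)\text{ and in }L^2(\Om\cap O),
\end{equation}
and $\langle\Lambda_{b^n}g,\phi\rangle\to\langle\Lambda g,\phi\rangle$ for
all $g,\phi$ as above. We do not require $\Lambda$ to be independent of
the sequence.

The $L^2$ condition near $\Gamma$ serves only to define the flux, and it
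can be dropped if the measurements are recorded in another form. Attach a
small region $U$ to $\Om$ along an arc of $\Gamma$, as in Section 3, and
put $b^n=0$ in $U$. Let $G_n$ be the Dirichlet Green function of $L_{b^n}$
in the enlarged domain. Its restriction to $U\times U$ is computed from
$\Lambda_{b^n}$ by the linear equation \eqref{glue} below.

\begin{theorem}\label{main}
Let $\Om\subset\R^2$ be a bounded Lipschitz domain and let
$\Gamma\subset\del\Om$ be any nonempty relatively open set.
\begin{itemize}
\item[(i)] Every $b\in L^2(\Om)$ can be reconstructed from $\Lambda_b$.
\item[(ii)] Every $b\in L^1(\Om)$ which is square integrable near $\Gamma$
has a Dirichlet-to-Neumann map, and can be reconstructed from any such map.
\item[(iii)] Let $b\in L^1(\Om)$ be arbitrary, and let
$b^n\in C_c^\infty(\Om)$ tend to $b$ in $L^1(\Om)$. Then a subsequence of
$G_n$ converges on $U\times U$, and $b$ can be reconstructed from any such
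limit.
\end{itemize}
\end{theorem}

Part (i) already contains the reconstruction theorem of \cite{tamasan}.
In the last section we show that $L^1$ cannot be replaced by finite
measures with their weak convergence.

Several ingredients are classical. The similarity principle is due to Bers
and Vekua \cite{vekua}. The series \eqref{phase} is Lindel\"of's summation
of a logarithm \cite{hardy}. Functions of Mittag-Leffler type were used
by Ikehata \cite{ikehata} to locate inclusions. Nonlinear holomorphic
phases appear in Bukhgeim \cite{bukhgeim} and in \cite{IUY,harrach}.
Equation \eqref{bie} is a local counterpart of the boundary integral
equations in \cite{nachman,tamasan}, and the passage to the Green function
of an enlarged domain follows Lassas and Uhlmann \cite{LU}.

\section{Proof of the theorems \ref{continuation} and \ref{inversion}}

We identify vectors with complex numbers, extend $B$ by zero, and set
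\[
c_n=\frac{b^n}4,\qquad
\dbinv\mu=\frac1{\pi z}*\mu,\qquad I=\frac1{\pi|z|}*B .
\]
The function $I$ is locally integrable, and it is bounded on
$\ol{D_\rho}$. Constants $C$ may depend on $B$, $\rho$ and the sets
involved, but never on $n$.

If $u$ is real and $L_nu=0$, then $w=\del u$ solves
\begin{equation}\label{direct}
\dba w=-c_nw-\ol{c_nw}.
\end{equation}
We pair this equation with
\begin{equation}\label{adjoint}
\dba f=c_n(f-\ol f).
\end{equation}
For $v=\im f$, equation \eqref{adjoint} says that $\nabla\re f$ is the
rotation of $\nabla v-b^nv$ by $-\pi/2$. Hence the imaginary parts of its
solutions are locally exactly the real solutions of $L_n^*v=0$. Real
constants solve \eqref{adjoint}. Since $\dba(fw)=-2\re(c_n\ol fw)$ is real,
\begin{equation}\label{closed}
\text{the form }\re(fw\,dz)\text{ is closed.}
\end{equation}

Let $F$ solve \eqref{direct} or \eqref{adjoint} in an open set
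$W\subset\D$. Put $\mu_F=\dba F/F$ at the points of $W$ where $F\neq0$,
and $\mu_F=0$ elsewhere. Then $\mu_F$ is bounded, and Weyl's lemma gives
the similarity principle
\begin{equation}\label{similarity}
F=e^{\dbinv\mu_F}K_F,\qquad K_F\text{ holomorphic in }W,\qquad
|\mu_F|\le B/2,\quad|\dbinv\mu_F|\le I .
\end{equation}
The function $e^I$ need not be integrable. However, if $K$ is holomorphic
then $\log|K|$ is subharmonic, and therefore
\begin{equation}\label{submean}
|K|\le Ne^{2I}\text{ a.e. in }W\quad\Longrightarrow\quad
|K|\le CN\text{ on compact subsets of }W .
\end{equation}

We begin with two estimates of Harnack type.

\begin{lemma}\label{gradient}
Let $2\rho<R\le1$, and let $h>0$ solve $L_nh=0$ in $D_R$. On each compact
subset of $D_R$ we have $|\del h|\le Ce^Ih(0)$ and
$|K_{\del h}|\le Ch(0)$.
\end{lemma}
\begin{proof}
The second bound follows from the first by \eqref{submean}. Decreasing
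$R$, we may assume that $h$ is smooth on $\ol{D_R}$. We may also assume
that $b^n$ has compact support in $D_R$. Indeed, multiplication of $b^n$
by cut-off functions increasing to $1$ preserves the bound $|b^n|\le B$,
and the solutions with the boundary values of $h$ converge to $h$ in $C^1$.

It is then enough to treat the Poisson kernel $p\ge0$ of $L_n$ with pole
$\zeta\in\del D_R$, since $h$ is a positive superposition of these
kernels. The function $p$ is the classical Poisson kernel plus a smooth
function which vanishes on $\del D_R$ and is harmonic near it. Let
$\mu=\mu_{\del p}$ and
\[
S(z)=\dbinv\mu(z)+\ol{(\dbinv\mu)(R^2/\ol z)} .
\]
The second term is holomorphic near $\ol{D_R}$ and bounded by $C$ on
compact subsets of $D_R$, and $S$ is real on $\del D_R$. The tangential
derivative of $p$ vanishes on $\del D_R\setminus\{\zeta\}$, so $z\del p$
is real there. By reflection, the holomorphic function $ze^{-S}\del p$
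extends to a rational function. It vanishes at $0$ and $\infty$, and its
only pole is a double pole at $\zeta$. Hence it is a multiple of
$z/(z-\zeta)^2$, and
\[
\del p(z)=e^{S(z)-S(0)}\frac{\zeta^2}{(z-\zeta)^2}\,\del p(0).
\]
Finally $|\del p(0)|\le Cp(0)$, because $p$ is nonnegative and harmonic in
$D_{2\rho}$.
\end{proof}

\begin{lemma}\label{harnack}
Let $W\subset\D$ be a domain and let $z_0\in W$ satisfy $I(z_0)<\infty$.
Suppose that, in $W$, $g>0$ solves $L_n^*g=0$, $f$ solves \eqref{adjoint},
and $|\im f|\le g$. Then, on each compact subset of $W$,
\[
g+|f-f(z_0)|\le Ce^Ig(z_0),
\]
where $C$ may depend on $z_0$.
\end{lemma}
\begin{proof}
First let $W$ be a disc. If $F$ solves \eqref{adjoint} and $\im F>0$, then
$\log F-\dbinv\mu_F$ is holomorphic. Its imaginary part is bounded by
$\pi+I\in L^1(W)$, so its oscillation on a compact set is at most $C$.
Thus $|F|\le Ce^I|F(z_0)|$ on that set. Let $\hat g$ be the solution of
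\eqref{adjoint} with $\im\hat g=g$ and $\re\hat g(z_0)=0$. The claim
follows by taking $F=\hat g$ and $F=2\hat g+f-\re f(z_0)$. For general $W$
we use finitely many chains of discs, and in each overlap we fix a point
at which $I$ is finite.
\end{proof}

Next we control the exponential factor in \eqref{similarity} on lines.
Call a family $\mathcal L$ of lines \emph{regular} if
\[
\omega(r):=\sup_{x\in\ell\in\mathcal L}\ \frac1r\int_{|z-x|<r}B
\longrightarrow0\qquad\text{as }r\to0 .
\]

\begin{lemma}\label{lines}
(a) Consider the pencil of lines through $0$, or a pencil of parallel
lines. Almost every line $\ell$ of the pencil lies in a regular family
which contains lines of the pencil arbitrarily close to $\ell$ on both
sides.

(b) Let $\mathcal L$ be regular and $1\le k<\infty$. The norms
$\|e^{\dbinv\mu}-1\|_{L^k(\ell\cap\D)}$ are bounded, and tend to zero as
$\|\mu\|_{L^1}\to0$, uniformly over $\ell\in\mathcal L$ and over bounded
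functions $\mu$ with $|\mu|\le B$.
\end{lemma}
\begin{proof}
(a) Parametrize the pencil as $\ell_t$, by angle or by distance, and let
$\beta_N(t)=\int_{\ell_t}(B-N)_+$. Since $B$ is supported in
$2\rho\le|z|\le1$, we have $\|\beta_N\|_{L^1}\to0$ as $N\to\infty$, and
\[
\sup_{x\in\ell_t}\frac1r\int_{|z-x|<r}B\le\pi Nr+C\beta_N^*(t).
\]
Here $\beta_N^*$ is the Hardy--Littlewood maximal function, which
decreases to $0$ a.e.\ by the weak type inequality. So the left side tends
to $0$ with $r$ for almost every $t$. By Egorov's theorem, applied to
dyadic $r$, the convergence is uniform outside a set of $t$ of arbitrarily
small measure. The density points of these sets of uniform convergence
have the required property.

(b) Suppose that $\nu$ is bounded, has compact support, and satisfies
$\int_{|z-x|<r}|\nu|\le\kappa r$ for all $x\in\ell$ and $r>0$. Let $j\ge2$
and $q=j/(j-1)$. We use two classical theorems, see \cite{garnett}. By M.
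Riesz's theorem, the Cauchy integral $F$ of $\phi\in L^q(\ell)$ has norm at
most $Cj\|\phi\|_{L^q}$ in the Hardy space $H^q$ of either half plane. By
Carleson's theorem, $\int|F|^q|\nu|\le C\kappa\|F\|_{H^q}^q$ on either half
plane. Both constants are absolute. Duality and H\"older's inequality give
\begin{equation}\label{carleson}
\|\dbinv\nu\|_{L^j(\ell)}\le Cj\,\kappa^{1-1/j}\|\nu\|_{L^1}^{1/j}.
\end{equation}
Since $\omega$ is bounded, we obtain
$\|\dbinv\mu\|_{L^j(\ell)}\le C_j\|\mu\|_{L^1}^{1/j}$.

Now let $\nu$ be the part of $\mu$ within distance $\delta$ of $\ell$.
Covering this strip by discs of radius $2\delta$ centered on $\ell$, we
see that we can take $\kappa=C\sup_{r\le2\delta}\omega(r)$. For $\delta$
small, depending only on $k$ and $\omega$, estimate \eqref{carleson} lets
us sum the exponential series and bound
$\int_{\ell\cap\D}e^{2k|\dbinv\nu|}$. Also
$|\dbinv(\mu-\nu)|\le\|B\|_{L^1}/\delta$ on $\ell$. Hence
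$\int_{\ell\cap\D}e^{2k|\dbinv\mu|}\le C_k$. We conclude by
$|e^S-1|\le|S|e^{|S|}$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuation}]
Let $a\ne0$ lie on a line through $0$ with the property in Lemma
\ref{lines}(a). Fix a point $a'$ on the ray through $a$, and radii
$R_0,R_1$, with
\[
\max(|a|,2\rho)<|a'|<R_0<R_1<1 .
\]
We choose $a'$ so that the perpendicular to the ray at $a'$ is by itself a
regular family. Constants may now also depend on these choices and on
$\sup_nG_n(0,\rho)$, but not on $s$, $\eta$ or $m$.

\emph{Step 1: a thin neighborhood of the segment.} Let $E$ be the union of
$D_\rho$ and a thin open triangle containing $(0,a]$. The triangle has a
vertex at $0$, two sides on lines of the regular family, and its third
side on the perpendicular at $a'$. Let $\Sigma=\del E\cup[0,a]$. Lemma
\ref{lines}(b) holds on $\Sigma$, uniformly in $E$, since on $T$ it is
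trivial. As the triangle narrows, $\int_EB\to0$.

Consider a function $F=e^{\dbinv\mu}K$, where $\mu$ is bounded,
$|\mu|\le B$, and $K$ is holomorphic in $D_{R_0}$. Then
$F^E=e^{-\dbinv(1_E\mu)}F$ is holomorphic in $E$ and continuous on
$\ol E$. By Lemma \ref{lines}(b) we can choose $E=E_s\Subset D_{R_0}$,
with angle tending to zero as $s\to0$, so that for all such $F$
\begin{equation}\label{thin}
\|F\|_{L^4(\Sigma)}\le C\sup_{D_{R_0}}|K|,\qquad
\|F-F^E\|_{L^2(\Sigma)}\le s^2\sup_{D_{R_0}}|K| .
\end{equation}

Lindel\"of's theorem \cite[\S4.11]{hardy} states that
$\sum_{j\ge1}j^{-\eta j}\xi^j\to\xi/(1-\xi)$ as $\eta\to0$, locally
uniformly in $\C\setminus[1,\infty)$. Let $\lambda(z)=\log(1-a/z)$, with
the principal branch. Dividing by $\xi$ and integrating, we find
$\eta_0(s)>0$ such that $|\Phi-is\lambda|\le s^2$ outside $E$ for
$\eta<\eta_0(s)$. Since $|\im\lambda|\le\pi$ and
$\|\lambda\|_{L^4(\del E)}\le C$, it follows that
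\begin{equation}\label{phaseest}
|e^{\pm\Phi}|\le C\text{ outside }E,\qquad
\|e^\Phi-1-is\lambda\|_{L^2(\del E)}\le Cs^2 .
\end{equation}
No bound on $\Phi$ inside $E$ will be needed.

\emph{Step 2: solutions of \eqref{adjoint} with an essential singularity.}
Take any sequence of triples $(s,\eta,m)$ with $s\to0$, $\eta<\eta_0(s)$
and $0\ne m\in L^2(T)$, such that
\begin{equation}\label{relaxed}
m-\Pi\big(e^{-\Phi}\Rc(e^\Phi m)\big)\quad\text{is a real constant.}
\end{equation}
Then $m$ extends holomorphically to $D_\rho$, and the constant is
$\re m(0)$.

Fix one triple for the moment and let $f=e^\Phi m$. We have
$m=P_+(e^{-\Phi}\Rc f)+t$ with $t$ real. The function $e^\Phi$ is
holomorphic for $z\neq0$ and equals $1$ at infinity. Thus $P_+(e^\Phi)=1$
and $P_+e^\Phi P_-=0$, whence $P_+f=\Rc f+t$. The principal part $P_-f$
is holomorphic for $z\neq0$. Define $\Rc_n$ by \eqref{defR} with $Q_n$ in
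place of $Q$, and put
\[
f_n=P_-f+\Rc_nf+t .
\]
Then $f_n\to f$ locally uniformly in $D_{2\rho}\setminus\{0\}$. By
Cauchy's formula and $\Rc_nP_+=0$,
\begin{equation}\label{represent}
\im f_n(\zeta)=-2\re\int_Tf_n(z)\,\del_zG_n(z,\zeta)\,dz
\end{equation}
for $\rho<|\zeta|<2\rho$. The right side solves $L_n^*v=0$ for
$\rho<|\zeta|<1$. Hence $f_n$ extends to a solution of \eqref{adjoint} in
$\D\setminus\{0\}$, and \eqref{represent} holds for $\rho<|\zeta|<1$. The
extension is single valued, because it is so near $T$.

Let $S=\dbinv\mu_{f_n}$. By \eqref{similarity},
\[
f_n=e^{\Phi}e^SH
\]
with $H$ holomorphic in $\D\setminus\{0\}$. Let $K$ be the regular part of
the Laurent series of $H$, and let $M=\sup_{D_{R_0}}|K|$. In $D_\rho$ the
function $S$ is holomorphic and bounded uniformly in $n$. So
$H-e^{-S}m\to0$ uniformly on $|z|=\rho/2$ as $n\to\infty$. It follows that
$H-K\to0$ uniformly for $|z|\ge\rho$, and $K-e^{-S}m\to0$ uniformly on
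$D_{\rho/4}$. In particular $\liminf_nM>0$. Thus, for all large $n$,
\begin{equation}\label{choice}
\sup_{\rho\le|z|<1}|H-K|+|m(0)-e^{S(0)}K(0)|
+\Big|\int_T(f\del u-f_n\del u_n)\,dz\Big|\le s^2M .
\end{equation}
For each triple we choose any such $n$, with $n\to\infty$ along the
sequence of triples. The limits below are taken along that sequence.

\emph{Step 3: the basic identity.} Let $h>0$ solve $L_nh=0$ in $D_{R_1}$,
and let $F=e^SK\del h$. By Lemma \ref{gradient}, the estimates
\eqref{thin} apply to $F$, with holomorphic factor bounded by $CMh(0)$.
They also apply to $e^S\del h$, with holomorphic factor bounded by
$Ch(0)$. We move the contour by \eqref{closed}, and then use
\eqref{choice} and \eqref{phaseest}:
\[
\re\int_Tf_n\del h\,dz=\re\int_{\del E}f_n\del h\,dz
=\re\int_{\del E}(1+is\lambda)F\,dz+O(s^2Mh(0)).
\]
By Cauchy's theorem,
$\int_{\del E}F\,dz=\int_{\del E}(F-F^E)\,dz=O(s^2Mh(0))$. Therefore
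\begin{equation}\label{basic}
\re\int_Tf_n\del h\,dz=s\re\int_{\del E}i\lambda\,e^SK\del h\,dz
+O(s^2Mh(0))=O(sMh(0)).
\end{equation}

\emph{Step 4: $f_n$ is close to a real constant.} Let
$A=\{R_1<|z|<1\}$. Taking $h=G_n(\cdot,\zeta)$ with $\zeta\in A$, we get
from \eqref{represent} and \eqref{basic}
\[
|\im f_n|\le CsM\,G_n(0,\cdot)\quad\text{in }A .
\]
Fix $z_0\in A$ with $I(z_0)<\infty$. Lemma \ref{harnack} in
$\D\setminus\{0\}$, with $f=0$ and base point $\rho$, gives
$G_n(0,z_0)\le C$. Let $\tau=\re f_n(z_0)$. The same lemma in $A$ gives
\begin{equation}\label{outer}
|f_n-\tau|\le CsMe^I\quad\text{on compact subsets of }A .
\end{equation}
Hence $|K|\le C(|\tau|+sM)e^{2I}$ on these sets. By \eqref{submean} and the
maximum modulus principle, $|K|\le C(|\tau|+sM)$ on compact subsets of
$\D$. In particular $0<M\le C|\tau|$ for small $s$. The construction is
homogeneous under multiplication of $m$ by nonzero real numbers, so we may
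normalize $\tau=1$. Then $M\le C$, and the functions $K$ are locally
bounded in $\D$.

The set $W=\D\setminus(\ol{D_\rho}\cup[0,a'])$ is connected. Each of its
compact subsets lies outside $E$ for small $s$, and there
$|f_n-1|\le Ce^I$. Since $f_n-1$ solves \eqref{adjoint}, it has a
holomorphic factor $K_{f_n-1}$. These factors are locally bounded in $W$
by \eqref{submean}, and tend to zero in $A$ by \eqref{outer}. By Vitali's
theorem they tend to zero in $W$. Thus $f_n\to1$ a.e.\ in $W$.

Now $\mu_{f_n}=c_n(1-\ol{f_n}/f_n)$ tends to zero a.e.\ and is dominated
by $B$. So $\|\mu_{f_n}\|_{L^1}\to0$, and $S\to0$ wherever $I$ is finite.
It follows that $K\to1$ a.e.\ in $A$, hence locally uniformly in $\D$. By
\eqref{choice} and Lemma \ref{lines}(b),
\begin{equation}\label{amplitude}
m(0)\to1,\qquad\|e^SK-1\|_{L^4(\del E)}\to0 .
\end{equation}

\emph{Step 5: conclusion.} Take $h=u_n$ in \eqref{basic} and write
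$w=\del u_n$. We use \eqref{choice}, \eqref{amplitude}, \eqref{thin}, and
Cauchy's formula together with $\lambda(z)=-\int_0^a(z-\xi)^{-1}d\xi$:
\begin{align}
\frac1{\pi s}\re\int_Te^\Phi m\,\del u\,dz
&=\frac1\pi\re\int_{\del E}i\lambda\,w^E\,dz+o(1)
=2\re\int_0^aw^E\,dz+o(1)\nonumber\\
&=2\re\int_0^aw\,dz+o(1)=u_n(a)-u(0)+o(1).\label{last}
\end{align}
All these quantities are bounded, by \eqref{thin}.

By \eqref{amplitude}, the constant in \eqref{relaxed} cannot vanish along
a sequence of triples. So there is $s_0>0$ such that the homogeneous form
of \eqref{bie} has only the zero solution for $s<s_0$, $\eta<\eta_0(s)$.
The operator $\Rc$ is real linear and compact on $L^2(T)$, hence
\eqref{bie} is uniquely solvable. Its solution has $\re m(0)=1$. It differs
from the one normalized in Step 4 by a real factor tending to $1$, and so
it also satisfies \eqref{last}.

For this solution the left side of \eqref{last} does not involve $n$,
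while $n$ can be chosen from any subsequence of the integers. Thus
$u_n(a)$ has only one limit point. Since the sequence $(s,\eta)$ was
arbitrary, \eqref{formula} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inversion}]
Let $u$ be a nontrivial real combination of $u^1,u^2$, and let $u_n$ be
the same combination of their approximants. Write
$w_n=\del u_n=e^{\dbinv\mu_n}K_n$ as in \eqref{similarity}. By Lemma
\ref{gradient} and \eqref{submean}, the $K_n$ are locally bounded in $\D$.
The operator $\dbinv$ is compact on $L^1(\D)$. Along a subsequence,
therefore, $\dbinv\mu_n$ converges a.e.\ and $K_n\to K$ locally uniformly.
Here $K\not\equiv0$, since $u$ is not constant in $D_{2\rho}$. So
$w_n\to w\ne0$ a.e. By dominated convergence
$\mu_n=-c_n-\ol{c_nw_n}/w_n$ converges in $L^1$, and with $c=b/4$ we get
\begin{equation}\label{limitw}
w=e^{\dbinv\mu}K,\qquad\mu=-c-\ol{cw}/w .
\end{equation}

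On almost every horizontal or vertical line, $w_n$ is bounded in
$L^2_{loc}$ by Lemma \ref{lines} and converges a.e., so it converges in
$L^1_{loc}$. Passing to the limit in $du_n=2\re(w_n\,dz)$, we see that on
such a line $u$ agrees a.e.\ with a primitive of $2\re(w\,dz)$. Thus
$\del u=w$ in measure.

Let $\mathcal T=\del\dbinv$ be the Beurling transform, which is of weak
type $(1,1)$. The difference quotient of $\dbinv\mu$ with real step $t$
equals $(\mathcal T+1)\int_0^1\mu(\cdot+rt)\,dr$. This is clear for smooth
$\mu$ and extends to $L^1$ by density. The averages converge to $\mu$ in
$L^1$, so $\del_1\dbinv\mu=(\mathcal T+1)\mu$ in measure. In the same way
$\del_2\dbinv\mu=i(\mathcal T-1)\mu$. The product and chain rules hold for
derivatives in measure. Hence \eqref{limitw} gives
$\dba w=\mu w=-2\re(cw)$. The real part of this identity is
$\Delta u+b\cdot\nabla u=0$, which proves \eqref{algebraic}.

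It remains to show that $X=\del u^1/\del u^2$ is real only on a null set.
If not, this set contains a density point $z_0$ at which $X$ is
approximately continuous and $I(z_0)<\infty$. Put $t=X(z_0)$. Applying
\eqref{limitw} to $u^1-tu^2$ and to $u^2$, we get
$X-t=e^{\dbinv\nu}\tilde K$ a.e., where $|\nu|\le B$ and
$\tilde K\not\equiv0$ is meromorphic. The mean of
$|\dbinv\nu-\dbinv\nu(z_0)|$ over $|z-z_0|<r$ is at most
\[
C\int\frac{B(x)}{|x-z_0|}\min\Big(1,\frac r{|x-z_0|}\Big)dx,
\]
which tends to zero with $r$. So, along a set of density one at $z_0$,
\[
X(z)-t=(k+o(1))(z-z_0)^N,\qquad k\ne0 .
\]
Approximate continuity forces $N\ge1$. Then the set where $X$ is real has
density zero at $z_0$, a contradiction.
\end{proof}

\section{Reconstructing convection coefficients from an arc}

Near a point of $\Gamma$ choose coordinates in which $\Om$ is given by
$x_2<\varphi(x_1)$, with $\varphi$ Lipschitz. For small $\delta>0$ let
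\begin{gather*}
\gamma=\{|x_1|<\delta,\ x_2=\varphi(x_1)\},\\
U=\{\varphi(x_1)<x_2<\varphi(x_1)+\delta-|x_1|\}.
\end{gather*}
Then $\ol U\cap\ol\Om=\ol\gamma\subset\Gamma$, and
$\Om'=\Om\cup\gamma\cup U$ is a Lipschitz domain. We extend all
coefficients by zero to $\Om'$. For $b^n\in C_c^\infty(\Om)$ let $G_n$ be
the Dirichlet Green function of $L_n=L_{b^n}$ in $\Om'$. For real
$F\in C_c^\infty(U)$ we write
\[
v_n=\int G_n(\cdot,y)F(y)\,dy .
\]

\begin{lemma}\label{compact}
For any sequence $b^n\in C_c^\infty(\Om)$, the functions $v_n$ are
uniformly bounded in $\Om'$, and a subsequence of
$G_n+\frac1{2\pi}\log|x-y|$ converges locally uniformly on $U\times U$.
\end{lemma}
\begin{proof}
By the maximum principle, $N=\max|v_n|$ is attained on $\supp F$. On that
set the harmonic measure of $\ol\gamma$ in $U$ is at most some $\theta<1$.
Since $-\Delta v_n=F$ in $U$ and $v_n=0$ on $\del U\setminus\gamma$, we
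get $N\le C_F+\theta N$. This proves the first claim. As $G_n>0$, it also
bounds $G_n$ in $L^1_{loc}(U\times U)$. The regular parts are harmonic in
$(x,y)\in U\times U$, so they form a normal family.
\end{proof}

To relate $G_n$ to the Dirichlet-to-Neumann map we need two standard
facts about $L^2$ coefficients. We use the theorem of Jerison and Kenig
\cite{JK} that $\Delta:W_0^{1,3}(V)\to W^{-1,3}(V)$ is an isomorphism on
a bounded planar Lipschitz domain $V$. We also use the imbeddings
$W^{1,3}(V)\subset C(\ol V)$ and $L^{6/5}(V)\subset W^{-1,3}(V)$. The
second one gives
\begin{equation}\label{perturb}
\|b\cdot\nabla u\|_{W^{-1,3}}\le C\|b\|_{L^2}\|\nabla u\|_{L^3}.
\end{equation}
For $b^n\in C_c^\infty$, the Fredholm alternative and the maximum
principle give unique solvability of the Dirichlet problem in $W^{1,3}$.

\begin{lemma}\label{local}
Assume \eqref{approx}. Let $V=\Om$ or $V=\Om'$, and let
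$\chi\in C_c^\infty(O)$. If $u\in W^{1,3}(V)$ and $L_nu=-F\in L^2(V)$, then
\[
\|\chi u\|_{W^{1,3}(V)}\le C\big(\|u\|_{L^\infty(V)}+\|F\|_{L^2(V)}
+\|u\|_{W^{2/3,3}(\del V)}\big),
\]
with $C$ independent of $n$.
\end{lemma}
\begin{proof}
By a partition of unity we may assume that $\|b^n\|_{L^2(\supp\chi)}$ is
small for all $n$. We have
\[
\Delta(\chi u)=-b^n\cdot\nabla(\chi u)+u\,b^n\cdot\nabla\chi
+2\nabla\cdot(u\nabla\chi)-u\Delta\chi-\chi F .
\]
The first term on the right is absorbed by means of \eqref{perturb}. The
others are bounded in $W^{-1,3}$ by $C(\|u\|_{L^\infty}+\|F\|_{L^2})$.
\end{proof}

\begin{lemma}\label{strong}
Let $b\in L^2$, and let $u\in W^{1,3}_{loc}$ solve $L_bu=0$ in a domain.
If $u$ attains its maximum or its minimum there, then $u$ is constant.
\end{lemma}
\begin{proof}
Otherwise we may assume that $u\ge0$, that $u\not\equiv0$ and that $u$ has
a zero. Near a boundary point of the zero set we find arbitrarily small
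discs $|x-x_0|<r$ in which $u>0$ and whose boundary contains a zero of $u$.
On the annulus $r/2<|x-x_0|<2r$ the scale invariant norm $\|b\|_{L^2}$ is
small. By \eqref{perturb}, the Dirichlet problem there is uniquely solvable
in $W^{1,3}$, continuously in $b$. So the weak maximum principle holds, by
approximation. Moreover, the solution equal to $1$ on the inner circle and
to $0$ on the outer one is within $1/4$ of the harmonic function with the
same data. It is therefore at least $1/4$ on $|x-x_0|=r$. By comparison
$u>0$ on this circle, a contradiction.
\end{proof}

If $b\in L^1(\Om)$ is square integrable near $\Gamma$, then cutting off
and mollifying gives a sequence with \eqref{approx}. The expression
\eqref{dn} depends on $\phi$ only through its trace, so we may take
$\phi\in C_c^\infty(O)$. By the maximum principle and Lemma \ref{local},
\begin{equation}\label{dnbound}
|\langle\Lambda_{b^n}g,\phi\rangle|\le
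C\|g\|_{W^{2/3,3}}\|\phi\|_{W^{1,3/2}},
\end{equation}
where $C$ depends on $\supp\phi$ but not on $n$. A diagonal argument now
shows that $b$ has a Dirichlet-to-Neumann map.

If $b\in L^2(\Om)$ we can take $O=\R^2$. The solutions of $L_nu_n=0$ with
trace $g$ are then bounded in $W^{1,3}(\Om)$. Their weak limits solve
\eqref{conveq}, and the solution is unique by Lemma \ref{strong}. Thus
$\Lambda_b$ is well defined and is the limit of $\Lambda_{b^n}$. In
particular, part (i) of Theorem \ref{main} is a special case of part (ii).

\begin{theorem}[Gluing]\label{gluing}
Assume \eqref{approx}, and let $\Lambda$ be the limit of $\Lambda_{b^n}$.
Then $v_n|_U$ converges uniformly to the unique
$v\in W_0^{1,3}(\Om')|_U$ such that
\begin{equation}\label{glue}
\int_U\nabla v\cdot\nabla\phi\,dx+\langle\Lambda g,\phi\rangle
=\int_UF\phi\,dx,\qquad\phi\in C_c^\infty(\Om').
\end{equation}
Here $g$ is $v|_\gamma$, extended by zero to $\del\Om$.
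\end{theorem}
\begin{proof}
Adding the exterior of $\ol\Om$ to $O$, we may assume that
$\ol U\subset O$. Each $v_n$ satisfies \eqref{glue} with $\Lambda_{b^n}$
and with its own trace $g_n$. By Lemmas \ref{compact} and \ref{local},
every subsequence has a further subsequence which converges near $\ol U$,
uniformly and weakly in $W^{1,3}$. Let $v$ be the limit and $g$ its trace.
The solutions of $L_nu=0$ in $\Om$ with traces $g_n-g$ tend to zero
uniformly. By Lemma \ref{local} they also tend to zero weakly in
$W^{1,3}$, locally in $O$. Hence
$\langle\Lambda_{b^n}(g_n-g),\phi\rangle\to0$, and $v$ solves \eqref{glue}.

For uniqueness, let $v$ solve \eqref{glue} with $F=0$. Then $v$ is
harmonic in $U$ and vanishes on $\del U\setminus\gamma$. Extend it to $\Om$
by the solution of $L_nu=0$ with trace $g$. These extensions are bounded by
$\max|g|$. By Lemma \ref{local}, a subsequence converges weakly in
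$W^{1,3}_{loc}(\Om'\cap O)$ to a function $\tilde v$. Equation \eqref{glue}
says that $L_b\tilde v=0$ in $\Om'\cap O$. If $g\neq0$, then $|\tilde v|$
attains its maximum on $\gamma$. By Lemma \ref{strong}, $v$ is then a
nonzero constant, which is impossible. So $g=0$ and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (ii) we solve \eqref{glue} for each $F$. By Theorem \ref{gluing}
and Lemma \ref{compact}, the kernel of the map $F\mapsto v$ is the limit
$G$ of $G_n$ on $U\times U$. So it is enough to prove (iii).

A limit $G$ exists by Lemma \ref{compact}. Passing to a further
subsequence, which does not change $G$, we may assume that $b^n\to b$
a.e.\ and that $\sup_n|b^n|\in L^1$. Fix distinct points
$y_0,y_1,y_2\in U$. Any point of $\Om$ can be joined to $y_0$ by a simple
polygonal arc in $\Om'\setminus\{y_1,y_2\}$. We apply the Riemann mapping
theorem to a thin neighborhood of the arc and restrict to a smaller disc.
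In this way $\Om$ is covered by countably many sets $\psi(\D)$, where
$\psi$ is holomorphic and injective near $\ol\D$, $\psi(0)=y_0$ and
$\psi(\ol\D)\subset\Om'\setminus\{y_1,y_2\}$. These maps do not depend
on $b$.

For each $\psi$ choose $\rho$ with $\psi(D_{2\rho})\subset U$. By
conformal invariance, the fields $\ol{\psi'}\,(b^n\circ\psi)$ and the
kernels $G_n(\psi(z),\psi(\zeta))$ satisfy (H1) and (H2), with the known
function
\[
Q(z,\zeta)=G(\psi(z),\psi(\zeta))+\frac1{2\pi}\log|z-\zeta| .
\]
The functions $u_n^j=G_n(\psi(\cdot),y_j)$, $j=1,2$, are positive
solutions in $\D$. On $D_{2\rho}$ they converge to the known functions
$u^j=G(\psi(\cdot),y_j)$. A linear relation among $1,u^1,u^2$ would extend
by analyticity to a relation among $1,G(\cdot,y_1),G(\cdot,y_2)$ in
$U\setminus\{y_1,y_2\}$. The poles rule this out.

Now \eqref{bie} and \eqref{formula} give $u^1$ and $u^2$ a.e.\ in $\D$,
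and \eqref{algebraic} gives $\ol{\psi'}\,(b\circ\psi)$. This recovers $b$
a.e.\ in $\psi(\D)$, and hence a.e.\ in $\Om$.
\end{proof}

The theorem has the following consequence for smooth coefficients and
their classical Dirichlet-to-Neumann maps.

\begin{corollary}\label{stability}
Let $\mathcal K\subset C_c^\infty(\Om)$ be a set of fields which vanish
in a fixed neighborhood of $\Gamma$, and suppose that $\mathcal K$ is
relatively compact in $L^1(\Om)$. If $b^n,\tilde b^n\in\mathcal K$ and
$\langle(\Lambda_{b^n}-\Lambda_{\tilde b^n})g,\phi\rangle\to0$ for all
$g,\phi$ as in \eqref{dn}, then $\|b^n-\tilde b^n\|_{L^1}\to0$.
\end{corollary}
\begin{proof}
By compactness and \eqref{dnbound}, every subsequence has a further one
along which $b^n$, $\tilde b^n$ and $\Lambda_{b^n}$ converge. The two limit
fields have a common Dirichlet-to-Neumann map, so they are equal.
\end{proof}

\section{Concluding Remarks}

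The reconstruction has three steps. First \eqref{glue} gives the Green
function in $U$. Next \eqref{bie} and \eqref{formula} continue two
solutions into $\Om$. Finally $b$ is found from the $2\times2$ system
\eqref{algebraic}. We obtain no rate of convergence. The proof uses that
$b$ is real, both in the similarity principle and in the positivity of
$G_n$.

Formula \eqref{formula} does not involve the inaccessible part of the
boundary. For $L^2$ coefficients this shows that the data determine the
domain as well. Suppose that two Lipschitz domains coincide near $\Gamma$
and carry $L^2$ fields with the same local map. Take $F\ge0$,
$F\not\equiv0$, supported in a small disc in $U$. In each enlarged domain,
$\lim v_n$ is continuous, positive inside and zero on the boundary, by
Lemmas \ref{local} and \ref{strong}. By \eqref{formula} the two limits
agree on the component $W$ of the intersection of these domains which
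contains $U$. So $\del W$ lies in both boundaries, and both enlarged
domains equal $W$.

We end by showing that the result stops at $L^1$. If weak convergence of
measures is allowed in \eqref{approx}, then a circular vortex sheet and
the zero field have a common Dirichlet-to-Neumann map. The same example
shows that boundedness in $L^1$ is not enough in Corollary
\ref{stability}, even for weak convergence of $b^n-\tilde b^n$.

\begin{proposition}
Let $\Om=\D$ and $\Gamma=\del\D$. There are smooth fields $b^n$, bounded
in $L^1$ and supported in a fixed compact subset of $\D$, which converge
weakly to a nonzero measure, while $\Lambda_{b^n}\to\Lambda_0$.
\end{proposition}
\begin{proof}
Choose real $\alpha,\beta\in C_c^\infty(-1,1)$ with $\int\beta=1$ and
$\int e^\alpha\beta=0$. Write $z=e^{t+i\theta}$, and let $e_r,e_\theta$ be
the polar unit vectors. For $n\ge2$ put
\[
\alpha_n(t)=\alpha(n(t+1)),\quad\beta_n(t)=n\beta(n(t+1)),\quad
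b^n=e^{-t}(\alpha_n'e_r+\beta_ne_\theta).
\]
These fields are bounded in $L^1$. They converge weakly to $e_\theta$
times arc length on the circle $|z|=1/e$. The function $y(t)e^{ik\theta}$
solves $L_nu=0$ exactly when
\[
y'=e^{-\alpha_n}p,\qquad p'=e^{\alpha_n}(k^2-ik\beta_n)y .
\]
The solution which is regular at the origin is $y=e^{|k|t}$ for
$t<-1-1/n$. For fixed $k$, Gronwall's inequality bounds $y$ and $p$
uniformly in $n$. Across the layer $|t+1|\le1/n$, the function $y$ therefore
changes by $O(1/n)$, and $p$ changes by
$-iky(-1)\int e^\alpha\beta+O(1/n)=O(1/n)$. Hence $y'(0)/y(0)\to|k|$. This
proves $\Lambda_{b^n}g\to\Lambda_0g$ for trigonometric polynomials $g$,
and \eqref{dnbound} extends the convergence to all $g$.
\end{proof}

\end{document}
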